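# Unrestricted Confluent Persistence with Logarithmic Updates and Optimal Queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** A data structure is confluently persistent if any of its past versions can be read, modified and melded with any other. We make every data structure built from records, arrays and pointers confluently persistent, with no restriction on melds or on in-degree. A version may be melded with itself, so versions may have exponential size.

Over $n$ update steps, each update step costs $O(\log n)$ expected amortized time and $O(\log n)$ amortized space. Each query step costs $O(\log\log n)$ worst-case time and is correct with high probability. This query time is optimal even when there are no melds. For linked structures of bounded in-degree, query steps can be done in $O(1)$ worst-case time, with update steps in $O(\log^{1+\varepsilon} n)$.

## 1. Introduction

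### Previous results

Driscoll, Sarnak, Sleator and Tarjan [7] made every linked structure of bounded in-degree *fully* persistent with constant overhead: any old version can be read or modified. Dietz [5] did the same for arrays, and hence for all data structures, with overhead $O(\log\log n)$.

Driscoll et al. asked for a method that also allows versions to be combined. This is *confluent* persistence [8]. Its difficulty is that melding a version with itself doubles its size. Two general solutions are known.

- **Fiat and Kaplan [9]** allow all melds. Their overhead is $O(e+\log n)$ time, with $O(e)$ words per assignment. Here $e$ is the *effective depth* of the version DAG, which can be $\Theta(n)$. They also give Monte Carlo variants with polylogarithmic time bounds.
- **Collette, Iacono and Langerman [2]** forbid melding two versions that share a node. They obtain $O(\log n)$ amortized time per modification and $O(\log d\,\log n)$ per pointer followed, where $d$ bounds the in-degree.

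Demaine's course [3] lists confluent persistence with small overhead as unsolved. Other work treats particular structures, such as tries [4] and sets [10], or static grammar-compressed graphs of bounded rank [11]. To my knowledge, no earlier transformation has logarithmic overhead for unrestricted melds. I also know of none that follows a pointer in sublogarithmic time, even under the restriction of [2].

### New results

Section 2 defines the model. Throughout, $n$ is the total number of steps made by updates.

**Theorem 1.** Unrestricted confluent persistence can be implemented on a word RAM with the following bounds.

1. The $n$ update steps take $O(n\log n)$ expected time and $O(n\log n)$ words in total. They are always correct.
2. Each query step takes $O(\log\log n)$ worst-case time. For any fixed $\beta$, the probability that any of the first $T$ query steps errs is at most $Tn^{-\beta}$. Queries do not modify the structure.

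**Theorem 2.** Fix $d$ and $\varepsilon>0$. Suppose that in every version each object has at most $d$ fields and at most $d$ incoming pointers. Then query steps can be done in $O(1)$ worst-case time, with the same error bound. The update steps take $O(n\log^{1+\varepsilon}n)$ expected time and space in total.

| Result | Melds | Degrees | Query step | Update step |
|---|---|---|---|---|
| [7] | none | bounded | $O(1)$ | $O(1)$ |
| [5] | none | any | $O(\log\log n)$ | $O(\log\log n)$ |
| [9] | all | any in-degree | $O(e+\log n)$ | $O(e+\log n)$ |
| [9], Monte Carlo | all | any in-degree | polylogarithmic | polylogarithmic |
| [2] | disjoint only | bounded | $O(\log n)$ | $O(\log n)$ |
| **Theorem 1** | all | any | $O(\log\log n)$ | $O(\log n)$ |
| **Theorem 2** | all | bounded | $O(1)$ | $O(\log^{1+\varepsilon}n)$ |

In both classical settings, therefore, arbitrary melds cost queries only a constant factor. The query bound of Theorem 1 is optimal (Section 8).

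The results have two limitations. I do not prove that the update bounds are optimal. Also, the restricted method of [2] is deterministic and uses constant space per modification, while ours is randomized and uses logarithmic space per update step.

Fiat and Kaplan prove a lower bound of $\Omega(e)$ bits per *assignment*. This does not conflict with Theorem 1, because we count every step of an update, including the steps that reach the assigned object.

### Approach

Following [9], we name an object by its path through the version DAG. We write this path as a string indexed by *time*. Following a pointer then replaces a prefix of the string by another prefix of the same length. Positions never shift, so all names can be cut along the same dyadic intervals. This leads to logarithmic updates.

A query cannot afford to build the new name. It represents the name by its maximal dyadic blocks that updates have already stored. Following a pointer can change logarithmically many of these blocks, but we show that the new blocks form only three implicitly described runs. The runs are found by binary search over the $\log n$ dyadic levels.

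## 2. Model and tools

A *heap* is a finite set of objects. An object has a field for each machine word $k$, called the *key* of the field. A field holds nil (initially), a one-word datum, or a pointer to an object of the same heap. Objects can thus be records, arrays or dictionaries.

*Versions* are heaps, numbered in order of creation. Version 0 is empty. A *handle* denotes one object of one version. There are six kinds of step.

- **new**$(u)$ creates a version consisting of a copy of $u$ and one fresh object. It returns a handle to that object.
- **write**$(h,k,x)$ creates a copy of the version of $h$ in which field $k$ of the object $h$ holds $x$. Here $x$ is nil, a datum, or a handle in the same version as $h$.
- **meld**$(u_1,u_2)$ creates the disjoint union of a copy of $u_1$ and a copy of $u_2$. We allow $u_1=u_2$.
- **lift**$(h,v,a)$ requires the version of $h$ to be the $a$-th parent of $v$. It returns a handle to the corresponding copy in $v$.
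- **read**$(h,k)$ returns the contents of a field. A pointer is returned as a handle.
- **equal**$(h,h')$ tests whether two handles in one version denote the same object.

An *update* is any sequence of steps, and the handles it produces remain valid forever. A *query* starts from such handles and uses only read and equal. The handles it produces are discarded before the next update step.

An ordinary program that keeps $O(1)$ pointers in registers, and its other pointers in the heap, needs $O(1)$ steps per instruction: it lifts its registers after each new version. To combine two versions, it melds them and continues on the union.

The word size is $\omega\ge\log n$, and we assume that $n$ is known. Otherwise we use fingerprints of $\Theta(\omega)$ bits in Section 6, double a guess for $n$ when necessary, and replay the logged update steps. This costs a constant factor.

We use three published tools, each on $O(n)$ items and in linear space.

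**(T1) Dictionaries [6].** Lookups take $O(1)$ worst-case time. Insertions take $O(1)$ expected amortized time.

**(T2) Level ancestors [1].** In a rooted tree, one can add a leaf, or find the ancestor of a vertex at a given depth, in $O(1)$ time.

**(T3) Fully persistent arrays [5]; see also [15].** A lookup in any version takes $O(\log\log n)$ worst-case time. Deriving a new version from any version by one store takes $O(\log\log n)$ expected amortized time.

We use (T3) for *coloured ancestor queries*. A tree grows by leaves, each added with $O(1)$ colours. A query asks for the nearest ancestor of a vertex that has a given colour. (A vertex is its own ancestor.) To answer it, number the colours using (T1), and give each vertex an array version that maps colours to answers.

## 3. Pedigrees

Let $N=2^L$ be the least power of two greater than $n$. The *pedigree* of an object in version $v$ is a string in $\{0,1,2\}^N$, with positions $0,\dots,N-1$, defined as follows.

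- A fresh object has symbol 2 at position $v$ and zeros elsewhere.
- A copy from the $a$-th parent has the pedigree of its original, with position $v$ changed to $a$.

By induction, pedigrees in version $v$ are zero after position $v$, and distinct objects of $v$ have distinct pedigrees.

A *dyadic interval of level $i$* has the form $[m2^i,(m+1)2^i)\subseteq[0,N)$. These intervals form a binary tree. We write $I_i(w)$ for the level-$i$ interval containing $w$, and $P[I]$ for the restriction of $P$ to $I$. A *block* is a string on a dyadic interval. The interval is part of its identity.

Call a version $w$ a *write* if a write step created it. Let $M_w$ be the pedigree, in version $w$, of the modified object. If a pointer was written, let $Q_w$ be the pedigree of its target in version $w$. Both strings have symbol 1 at $w$ and zeros after $w$.

A write $w$ **fits** a block $Y$ on $I$ if $w\in I$ and $Y$ agrees with $M_w$ on $[\min I,w]$. Let $\tau(Y)$ be the largest write that fits $Y$, or 0 if there is none. A whole pedigree is a block on $[0,N)$.

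The next lemma is the pedigree rule of Fiat and Kaplan, in our notation.

**Lemma 1.** Let an object have pedigree $P$, and let $w$ be the largest write with key $k$ that fits $P$. If there is no such write, field $k$ of the object is nil. If $w$ wrote nil or a datum, the field holds that value. If $w$ wrote a pointer, the field points to the object with pedigree
$$P'=Q_w[0,w]\;P(w,N). \tag{1}$$

*Proof.* We use induction on the version $v$ of the object. No write after $v$ fits $P$, and no write fits a fresh object. Version $v$ is a write that fits $P$ exactly when it modified this object. If it modified field $k$, the claim is immediate.

Otherwise the field is inherited from the original object, whose pedigree differs from $P$ only at $v$. The same writes before $v$ fit both pedigrees. An inherited pointer stays inside the same copy of the parent, so its source and target receive the same symbol at $v$. Hence (1) is preserved. ∎

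## 4. Updates

Let $b=\lceil\log_2 L\rceil=\Theta(\log\log n)$. A level is *major* if it is a multiple of $b$ or equals $L$.

### Stored blocks

We keep a set of *stored* blocks, closed under taking halves. Initially it consists of the all-zero blocks.

Each stored block has exactly one record, which points to the records of its halves. A dictionary finds a record from its two halves or, at level 0, from its position and symbol. This is hash-consing, as in [14]. A stored block $X$ of major level also holds $\tau(X)$.

Stored blocks are zero beyond the newest version. A later write therefore never fits an existing block, and $\tau(X)$ never changes.

A handle produced by an update is represented by the record of its pedigree. The strings $M_w$ and $Q_w$ are also stored. The write $w$ keeps arrays of the records $M_w[I_i(w)]$ and $Q_w[I_i(w)]$ for $0\le i\le L$.

### Trees of writes

For each major level $j$ we keep a tree $T_j$ on the writes, with an extra root 0. The parent $p_j(w)$ is the largest write before $w$ that fits $M_w[I_j(w)]$, or 0 if there is none.

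Suppose $w$ fits a level-$j$ block $Y$. Then an earlier write fits $Y$ if and only if it fits $M_w[I_j(w)]$. Consequently:

> **(F)** The writes that fit a block $Y$ of major level $j$ are exactly the nonzero ancestors of $\tau(Y)$ in $T_j$.

### Entries

Let $j>0$ be major, let $j^-$ be the next lower major level, and let $K=I_j(w)$. The write $w$ has the *entries*
$$E_{j,i}(w)=\bigl(K,\;M_w[\min K,\min I_i(w))\bigr)\qquad\text{for } j^-\le i\le j.$$
For $j=L$ we include all $0\le i\le L$, and call these *root entries*. A write has $O(L)$ entries in total. Equal entries share one record. The empty entry of every such $K$ exists from the start.

If $I_i(w)$ is a left half, then $E_{j,i}(w)=E_{j,i+1}(w)$. Otherwise $E_{j,i}(w)$ extends $E_{j,i+1}(w)$ by the block of $M_w$ on the left sibling of $I_i(w)$. The length of that last block is the largest power of two dividing the length of the entry. Each nonempty entry thus has a unique description as a pair (shorter entry, block), and we keep these pairs in a dictionary.

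An entry $E=(K,A)$, with $A$ a string on $[\min K,c)$, holds a value $\operatorname{best}(E)$. This is the largest write $w'\in[\min K,c)$ such that $M_{w'}$ agrees with $A$ on $[\min K,w']$, or 0 if there is none.

When $w$ creates a *new* entry $E_{j,i}(w)$, this value is simply $p=p_j(w)$. Indeed, if $p\ge c$, then $p\in I_i(w)$ and $E_{j,i}(p)=E_{j,i}(w)$, so the entry was not new.

In $T_L$, we colour each write by its key. In $T_i$ with $i<L$, we give $w$ the colours $E_{j,i}(w)$ and $E_{L,i}(w)$, where $j$ is the next major level above $i$.

**Lemma 2.** Let $Y$ be a block, not necessarily stored, on an interval $K$ of major level $j>0$. Let $J\subseteq K$ be dyadic, with $J=K$ unless $j=L$. Suppose that:

- no write to the right of $J$ fits $Y$; and
- we are given the record of $Y[J]$ and an entry $E=(K,Y[\min K,\min J))$.

Then $\tau(Y)$ can be found in $O(\log\log n)$ worst-case time, using stored $\tau$-values only at levels below $j$.

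*Proof.* While $J=K$ or the level of $J$ is not major, split $J$ into halves $J_0,J_1$ and look up the pair $(E,Y[J_0])$. If it is an entry, replace $E$ by that entry and $J$ by $J_1$. Otherwise replace $J$ by $J_0$.

A write in $J_1$ that fits $Y$ has exactly the entry we looked up. So it remains true that no write to the right of $J$ fits $Y$. After at most $b$ rounds, $J$ has a major level $i<j$.

A write $w\in J$ fits $Y$ if and only if it fits $Y[J]$ and $E_{j,i}(w)=E$. By (F), the largest such write is the nearest ancestor of $\tau(Y[J])$ in $T_i$ with colour $E$. If there is none, then $\tau(Y)=\operatorname{best}(E)$. ∎

### Executing update steps

Every string we must store either differs from a stored string at one position $t$, or has the form (1) with $t=w$. In both cases, all of its blocks that avoid $t$ are already stored. We walk down the source strings towards $t$, and then find or create the $L+1$ blocks containing $t$, bottom-up.

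At level 0, the $\tau$-value is $t$ if $t$ is a write and the symbol is 1, and is 0 otherwise. At each higher major level we apply Lemma 2 with $J=K$. Storing a string therefore costs $O(L+(L/b)\log\log n)=O(L)$.

The steps are executed as follows.

- **new** and **lift** each store one string.
- **meld** records the parents of the new version.
- **equal** compares two records.
- **read**, on pedigree $P$, finds the nearest ancestor of $\tau(P)$ in $T_L$ with colour $k$. By (F), this is the write in Lemma 1. If it wrote a pointer, we store the string (1).
- **write** creates a version $w$ from a handle with pedigree $P$. Since $P$ and $M_w$ agree before $w$, we have $p_j(w)=\tau(P[I_j(w)])$, and the entries of $w$ can be built from blocks of $P$. We create these entries, add $w$ with its colours to each of the $O(L/b)$ trees, and then store $M_w$ and $Q_w$.

Each step takes $O(L)$ expected amortized time and $O(L)$ amortized space. This proves part 1 of Theorem 1. The additions in the next two sections stay within these bounds.

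*Remark.* Take $b=L$, replace (T1) by balanced trees, and replace (T3) by path-copied search trees. This section then gives a deterministic transformation with $O(\log^2 n)$ amortized time per step.

## 5. Reaching inside a stored block

Queries will need the sub-blocks of a stored block $X$ around a position $w$. Walking down to them is too slow. We can do better because $w$ will always be a write that fits $X$.

Call a pair of levels $(j,i)$ *allowed* if $j-i=2^a b$ for some $a\ge0$ and $2^ab$ divides $j$. Both levels are then major. There are at most $\sum_a L/(2^ab)\le 2L/b$ allowed pairs.

**Lemma 3.** With $O(L)$ extra time and space per update step, we can support the following operation in $O(1)$ time. Given an allowed pair $(j,i)$, a stored level-$j$ block $X$ and a write $w$ that fits $X$, return the record of $X[I_i(w)]$.

*Proof.* For each allowed pair $(j,i)$ we keep three things.

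1. Each stored level-$j$ block $X$ with $\tau(X)\ne0$ has a pointer $D_i(X)$ to $X[I_i(\tau(X))]$.
2. Each write $g$ has a pointer to $B_j(g)=P[I_j(g)]$, where $P$ is the pedigree of the handle passed to that write. This block agrees with $M_g$ before $g$, and $\tau(B_j(g))=p_j(g)$.
3. We keep the tree obtained from $T_j$ by contracting every edge between two writes in the same level-$i$ interval. Each write knows its class, and each class knows its depth and its top vertex. This tree grows by leaves, and we equip it with (T2).

To answer a request, first check whether $\tau(X)\in I_i(w)$. If so, return $D_i(X)$.

Otherwise consider the path in $T_j$ from $w$ down to $\tau(X)$. It exists by (F), and its vertices increase. Let $g$ be its first vertex outside $I_i(w)$. Then $g$ is the top vertex of the class that follows the class of $w$ on this path, so one level ancestor query finds it.

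Since $g$ fits $X$, the blocks $X$ and $B_j(g)$ agree before $g$. In particular they agree on all of $I_i(w)$. Moreover $\tau(B_j(g))=p_j(g)\in I_i(w)$. The answer is therefore $D_i(B_j(g))$.

It remains to compute the pointers of a new block $X$. We do so in order of increasing $j-i$. If $j-i=b$, walk down $b$ levels. Otherwise let $m=(i+j)/2$. Both $(j,m)$ and $(m,i)$ are allowed, and $\tau(X)$ fits $D_m(X)$. That sub-block is already complete, so one request to it gives $D_i(X)$.

A step creates $O(1)$ blocks per level and at most one leaf per contracted tree. Its extra cost is $O(L)$. ∎

**Lemma 4.** Let $w$ fit a stored level-$j$ block $X$. Consider a test on the levels $0,\dots,j$ that holds on an initial segment containing $0$ but not $j$. Suppose it can be evaluated at level $i$ in $O(1)$ time from the record of $X[I_i(w)]$. Then the lowest failing level $i$, and the record of $X[I_i(w)]$, can be found in $O(\log\log n)$ time.

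*Proof.* Maintain a failing level $h$, initially $j$, together with the record of $X[I_h(w)]$. The write $w$ fits each of these blocks.

1. Step down one level at a time until the answer is found or $b$ divides $h$.
2. Let $s$ be the largest number of the form $2^ab$ that divides $h$. Test level $h-s$ using Lemma 3. If it fails, set $h\leftarrow h-s$ and repeat this phase. Each repetition clears one bit of $h/b$.
3. Now $s$ divides $h$, and level $h-s$ passes. While $s>b$, halve $s$, test level $h-s$, and set $h\leftarrow h-s$ if it fails. Both properties are preserved, and all pairs used are allowed.
4. Step down at most $b$ levels to the answer.

The total time is $O(b+\log L)$. ∎

## 6. Queries

The set of stored blocks does not change during a query.

### Fingerprints

Choose independent random bit strings $\rho(t,1)$ and $\rho(t,2)$ of length $\lambda=\Theta(\log n)$ for every position $t$, and put $\rho(t,0)=0$. As in Zobrist hashing [17], the fingerprint of a string $A$ on an interval is
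$$\varphi(A)=\bigoplus_t\rho(t,A[t]).$$

Every stored block and every root entry holds its fingerprint, computed in $O(1)$ time when it is created. Two further dictionaries find these records by interval and fingerprint. Updates maintain these dictionaries but never rely on them.

For now, assume that every lookup or comparison by fingerprint gives the right answer. We bound the error probability at the end of the section.

### Pieces and cursors

By (1), each symbol of a pedigree $P$ met by a query comes from a stored string. So all level-0 blocks of $P$ are stored.

The **pieces** of $P$ are the maximal dyadic intervals $J$ for which $P[J]$ is stored. They partition $[0,N)$. The **cuts** of $P$ are the left ends of its pieces, together with $N$.

A *run* describes consecutive pieces, covering a range $[a,z)$, in $O(1)$ words. There are three types.

- A **single run** is one stored block.

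- A **descending run** is given by a pointer write $w$ and a level $g$. Put $c_i=\min I_i(w)$. Then $z=c_g$, the left end $a$ is one of the $c_i$, and the cuts in the run are the values $c_i\in[a,z)$. The contents are those of $Q_w$. The fingerprint of the run from $c_i$ onwards is
$$\varphi(Q_w[I_i(w)])\oplus\varphi(Q_w[I_g(w)]). \tag{2}$$

- An **ascending run** is given by a stored level-$j$ block $X$ and a write $w$ that fits it. Put $c_i=\max I_i(w)+1$. Then $z=c_j$, the left end $a$ is one of the $c_i$, and the cuts in the run are the values $c_i\in[a,z)$. The contents are those of $X$. The fingerprint of the run from $c_i$ onwards is
$$\varphi(X)\oplus\varphi(X[I_i(w)])\oplus\varphi(M_w[I_j(w)])\oplus\varphi(M_w[I_i(w)]). \tag{3}$$

Formulas (2) and (3) hold because $Q_w$ and $M_w$ are zero after $w$, and $X$ agrees with $M_w$ up to $w$.

A query represents a handle by a **cursor**. This is an immutable linked list of nonempty runs that describes the pieces of $P$ from left to right and ends in a sentinel at $N$. Cursors share tails.

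The list node for $[a,z)$ stores $\varphi(P[a,N))$. It also has pointers to the nodes $1,2,4,\dots,2^{\lceil\log_2 4L\rceil}$ places ahead, stopping at the sentinel. Prepending a node takes $O(\log L)$ time. A handle produced by an update has a cursor with one single run.

The first node holds $\varphi(P)$, so **equal** takes constant time.

**Lemma 5 (cut search).** Consider a test on the cuts of $P$ that holds on a nonempty initial segment of at most $4L$ cuts. Suppose it can be evaluated at $c$ in $O(1)$ time from $c$ and $\varphi(P[0,c))$. Then in $O(\log\log n)$ time we can find the last passing cut $c$, the value $\varphi(P[0,c))$, the list node containing $c$, and, if $c<N$, the record of the piece starting at $c$.

*Proof.* We have $\varphi(P[0,c))=\varphi(P)\oplus\varphi(P[c,N))$, so the left end of any run can be tested in $O(1)$ time. Try the forward pointers in order of decreasing length to find the last node whose left end passes. If it is the sentinel or a single run, we are done.

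Otherwise, let its range be $[a,z)$. Declare values $c_i\le a$ to pass and values $c_i\ge z$ to fail. For the remaining $c_i$, obtain $\varphi(P[c_i,N))$ from (2) or (3) and the fingerprint in the next list node.

In a descending run, use ordinary binary search to find the lowest passing level $i$. The required record is the left half of $Q_w[I_i(w)]$.

In an ascending run, use Lemma 4 to find the lowest failing level $i$. The last passing cut is $c_{i-1}$, and the required record is the right half of $X[I_i(w)]$. ∎

### Finding the relevant write

**Lemma 6.** Given a cursor for $P$, we can find $\tau(P)$ in $O(\log\log n)$ time. Every write that fits $P$ lies in one of the first $L+1$ pieces.

*Proof.* Let a cut $c$ pass if $P[0,c)$ is a root entry. The cut 0 passes.

Suppose $c>0$ passes. Then $P[0,c)=M_w[0,c)$ and $c=\min I_i(w)$ for some $w$ and $i$. All blocks of $P$ inside $[0,c)$ are blocks of $M_w$, so they are stored. Since $c$ is a cut, the pieces before it are exactly the maximal dyadic subintervals of $[0,c)$. There are at most $L$ of these. Their left ends have the form $\min I_{i'}(w)$ with $i'>i$, so they pass too. The passing cuts therefore form an initial segment of at most $L+1$ cuts.

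If a write $w$ fits $P$ and lies in the piece $I_i(w)$, then the left end of that piece passes, because of the entry $E_{L,i}(w)$. This proves the second claim.

Use Lemma 5 to find the piece $J$ that starts at the last passing cut, and look up the root entry of that cut. No write to the right of $J$ fits $P$. Lemma 2, with $K=[0,N)$, now gives $\tau(P)$. ∎

One coloured ancestor query in $T_L$ then gives the write $w$ of Lemma 1. This completes a **read** unless $w$ wrote a pointer.

### Following a pointer

**Lemma 7.** Given a cursor for $P$ and a pointer write $w$ that fits $P$, we can build a cursor for $P'=Q_w[0,w]\,P(w,N)$ in $O(\log\log n)$ time.

*Proof.* Let $J=I_j(w)$ be the piece of $P$ containing $w$, and let $X=P[J]$. By Lemma 6, a cut search with the test "$c\le w$" finds them. Let $G=I_g(w)$ be the piece of $P'$ containing $w$.

*The pieces of $P'$.* We claim that they are, from left to right:

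1. the left siblings of those $I_i(w)$, $g\le i<L$, that are right halves;
2. the interval $G$;
3. the right siblings of those $I_i(w)$, $g\le i<j$, that are left halves;
4. the pieces of $P$ to the right of $G\cup J$.

The interval $G\cup J$ is dyadic and contains a piece of $P$, so it is a union of pieces of $P$. Hence the listed intervals partition $[0,N)$.

Each listed interval carries a stored block of $P'$. In group 1 this is a block of $Q_w$, in group 3 it is a sub-block of $X$, and in group 4 it is unchanged from $P$.

Now consider the parent of a listed interval. If the parent contains $w$, it properly contains $G$, so its block in $P'$ is not stored. Otherwise the interval is in group 4, and its parent lies to the right of $w$, where $P'=P$. Again the parent's block is not stored. This proves the claim.

*Finding $G$.* For $i\le j$ we have
$$\varphi(P'[I_i(w)])=\varphi(X[I_i(w)])\oplus\varphi(M_w[I_i(w)])\oplus\varphi(Q_w[I_i(w)]). \tag{4}$$
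Use (4) with $i=j$ to decide whether $P'[J]$ is stored.

**Case A: $P'[J]$ is not stored.** Then $g<j$. Apply Lemma 4 to $X$ with the test "$P'[I_i(w)]$ is stored", evaluated by (4). This gives $g+1$, and then the records of $X[G]$ and $P'[G]$.

**Case B: $P'[J]$ is stored.** Then $g\ge j$. For a dyadic interval $I\ni w$ with $\max I=c-1$, we have
$$\varphi(P'[I])=\varphi(Q_w[I])\oplus\varphi(P[0,c))\oplus\varphi(M_w). \tag{5}$$
Let every cut $c\le w$ of $P$ pass. For a cut $c>w$, let $I$ be the smallest dyadic interval containing $w$ and $c-1$. Let $c$ pass if $\max I=c-1$ and $P'[I]$ is stored. By (5), this test takes $O(1)$ time. (A table of size $N$ gives the highest bit in which $w$ and $c-1$ differ.)

We claim that exactly the cuts $c\le\max G+1$ pass. If $c>w$ passes, then $I\subseteq G$, so $c\le\max G+1$.

Conversely, consider the right siblings of the intervals $I_i(w)$ for $j\le i<g$. They tile the part of $G$ to the right of $J$. Their blocks in $P$ are sub-blocks of $P'[G]$, hence stored. Their parents properly contain $J$. So they are pieces of $P$. Every cut $c$ with $w<c\le\max G+1$ therefore equals $\max I_i(w)+1$ for some $j\le i\le g$. For such a cut, $I\subseteq I_i(w)\subseteq G$ and $\max I=c-1$, so the cut passes.

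At most $2L+2$ cuts pass. Lemma 5 therefore finds $z=\max G+1$ and $\varphi(P[0,z))$. The block $P'[I_i(w)]$ is stored if its interval ends before $z-1$, and is not stored if it ends after $z-1$. If it ends at $z-1$, formula (5) decides. Binary search over $i$ now gives $g$ and the record of $P'[G]$.

*Building the cursor.* The cut $\max(G\cup J)+1$ is among the first $2L+2$ cuts of $P$, so Lemma 5 locates it. Copy its list node, moving the left end of the run to this cut, or take the sentinel if the cut is $N$. This represents group 4.

Then prepend an ascending run for group 3, a single run for $G$, and a descending run for group 1, omitting empty runs. Formulas (2) and (3) give their fingerprints. We create at most four list nodes. ∎

### Error probability

Consider an ideal execution in which each lookup or comparison by fingerprint is answered using the strings themselves. The strings that it stores and examines do not depend on $\rho$. This holds even if the user chooses steps according to earlier answers.

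The real execution agrees with the ideal one until an examined string has the same fingerprint as a different string on the same interval that is stored or compared with it. Each such pair collides with probability $2^{-\lambda}$. A query step examines $O(\log\log n)$ strings, and there are $O(n\log n)$ stored blocks and entries. With $\lambda=(\beta+2)L+O(1)$, a union bound gives error probability at most $Tn^{-\beta}$ over $T$ query steps.

We abort any query step that exceeds its time bound or makes an invalid access. This can happen only after a collision. Queries write only to scratch memory, so an error cannot damage the structure. This completes the proof of Theorem 1. ∎

## 7. Constant-time queries for bounded degree

We now prove Theorem 2. Each object caches its neighbourhood of radius $\Theta(\log\log n)$. A query walks inside this cache while one step of Theorem 1 runs in the background.

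Assume the keys are $1,\dots,d$, with $d\ge2$. Let $r=\lceil\gamma\log\log n\rceil$ for a small constant $\gamma>0$. For a sequence $\sigma$ of keys, let $x.\sigma$ be the object reached from $x$ by following those fields, if it exists.

### The augmented heap

We apply Theorem 1 to a heap in which each object $x$ has these additional fields:

- one back pointer for each incoming original pointer;
- a shortcut pointer to $x.\sigma$ for every $\sigma$ of length $r$;
- a datum giving the address of an immutable array $V_x$, kept outside the heap and called the *view* of $x$.

For each $\sigma$ of length at most $2r$ such that $x.\sigma$ exists, $V_x[\sigma]$ describes the original fields of $x.\sigma$. Each is given as nil, a datum, or the flag "pointer". The array element also holds
$$\Delta_x(\sigma)=\varphi(\text{pedigree of }x)\oplus\varphi(\text{pedigree of }x.\sigma).$$

When a version is copied, $x$ and $x.\sigma$ receive the same new pedigree symbol, so $\Delta_x(\sigma)$ does not change. Copies can therefore share views, and a meld needs no repair. A fresh object has a trivial view.

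After a write to an object $y$, we first repair the back pointers. New shortcuts and views are needed only for objects that reach $y$ in at most $2r$ steps. This set is the same before and after the write, since a shortest path to $y$ uses no pointer out of $y$.

The set has $d^{O(r)}$ members. We find them through back pointers and repair each in $d^{O(r)}$ steps. Lifting all handles in use after each internal write keeps the total at $d^{O(r)}$. A lift by the user becomes a chain of $d^{O(r)}$ internal lifts.

Choose $\gamma$ so that this bound is $O(\log^\varepsilon n)$. Theorem 1 then gives total expected time and space $O(n\log^{1+\varepsilon}n)$.

### Queries

A query handle consists of a cursor $C$ for an object $x$, the view $V_x$, and a sequence $\sigma$ of length less than $2r$ packed into $O(1)$ words. It denotes $x.\sigma$. Handles produced by updates are prepared in this form, with $\sigma$ empty.

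Reading a datum takes one access to $V_x$. Equality is tested using the fingerprint held by $C$, XORed with $\Delta_x(\sigma)$. Following a pointer produces a new handle with one more key in $\sigma$.

When $\sigma$ reaches length $r$, we attach a suspended computation to the handle. It reads the shortcut $\sigma$ from $C$ to obtain a cursor $C'$, and then reads the view of $C'$. By Theorem 1 it takes at most $\kappa r$ instructions, for a constant $\kappa$.

Handles derived from this one share the computation, and each further pointer step advances it by $\kappa$ instructions. This is the scheduling idea of [12]. When the sequence of a handle reaches length $2r$, the computation has been advanced at least $r$ times and has finished. We replace that handle by $C'$, its view, and the last $r$ keys, and attach a new computation.

These computations read only immutable data and write only to their own memory, so they can be interleaved freely. Sharing can only make one finish earlier. Every query step thus takes $O(1)$ worst-case time, and the error analysis of Section 6 applies unchanged. ∎

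## 8. Optimality of the query time

The bound of Theorem 1 is tight because objects may be arrays. The argument is the known reduction from predecessor search to persistent arrays (see [15]), which we include for completeness.

Pătraşcu and Thorup [13] prove the following. Predecessor search among $m$ keys of $2\log m$ bits, using $m\log^{O(1)}m$ words of $\Theta(\log m)$ bits, requires $\Omega(\log\log m)$ cell probes. This holds even with a small constant error probability.

View the keys as pairs $(k,t)\in\{1,\dots,m\}^2$ in lexicographic order. Create one object. For $t=1,\dots,m$, write $t$ into field $k$ for every key $(k,t)$, and save a handle $h_t$ to the result. This takes $O(m)$ update steps and no melds.

Now $\mathrm{read}(h_t,k)$ gives the predecessor of $(k,t)$ if that predecessor has first coordinate $k$. Otherwise it returns nil, and a table indexed by $k$ supplies the answer.

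Hence, with $\Theta(\log n)$-bit words and $n\log^{O(1)}n$ space, a query step requires $\Omega(\log\log n)$ time. By Theorem 1, this much time suffices under arbitrary melds.
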